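\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\fg}{\mathbf{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ls}{\operatorname{l}}
\newcommand{\rs}{\operatorname{r}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\title{The optimal constant in the noncommutative Amir-Cambern theorem}
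\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A von Neumann algebra, or a separable nuclear $C^*$-algebra, is shown to be $*$-isomorphic to every $C^*$-algebra at Banach-Mazur cb-distance less than $\sqrt2$ from it. The constant is optimal for both classes. The main step isolates a dominant subrepresentation in any dilation of an isomorphism of distortion less than $\sqrt2$. It also yields a linear bound for the Kadison-Kastler distance in terms of the cb-distance. We end with two non-isomorphic separable exact $C^*$-algebras at cb-distance $1$.
\end{abstract}

\section{Introduction}

The subject of this note is how far apart two non-isomorphic $C^*$-algebras must be as operator spaces. This is measured by Pisier's cb-distance
$$d_{cb}(\A,\B)=\inf\big\{\|T\|_{cb}\|T^{-1}\|_{cb}\ :\ T:\A\to\B\ \text{a linear cb-isomorphism}\big\}.$$
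We use \cite{Pa} and \cite{P} for operator spaces, and \cite{BO} for nuclearity and exactness.

By the theorem of Amir and Cambern \cite{A,Ca}, two commutative $C^*$-algebras at distance less than $2$ are $*$-isomorphic, and $2$ is optimal. Ricard and Roydor \cite{RR} found a noncommutative version: $d_{cb}(\A,\B)<1+\eps_0$ forces $\A\cong\B$, with $\eps_0=4\cdot10^{-6}$ if $\A$ is a von Neumann algebra and $\eps_0=3\cdot10^{-19}$ if $\A$ is separable and nuclear. We know of no later improvement of these values. Our main result gives the exact threshold.

\smallskip
\noindent\textbf{Theorem A.} \textit{Let $\A$ be a von Neumann algebra or a separable nuclear $C^*$-algebra. Every $C^*$-algebra $\B$ with $d_{cb}(\A,\B)<\sqrt2$ is $*$-isomorphic to $\A$. The constant is optimal in both cases, since}
$$d_{cb}\big(\bB(\ell_2)\oplus\bB(\ell_2),\bB(\ell_2)\big)=d_{cb}(\bK\oplus\bK,\bK)=\sqrt2 .$$

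Here $\bK$ is the algebra of compact operators on $\ell_2$. The proof in \cite{RR} is perturbative. It corrects an almost multiplicative map by the cohomological iteration of Johnson and Raeburn-Taylor. In the nuclear case it then appeals to the Kadison-Kastler stability theorem of Christensen, Sinclair, Smith, White and Winter \cite{C5}. Both tools require small errors, and we use neither.

What we keep from \cite{RR} is the observation that an isomorphism $T$ of distortion less than $\sqrt2$ sends unitaries to invertible elements. Writing $T=V^*\pi(\cdot)W$, we turn this fact into an indefinite $\pi$-invariant form, whose positive part is a subrepresentation that dominates $T$. For von Neumann algebras, the averaging theorem of Christensen and Sinclair \cite{CS} and one Riesz projection then produce an algebra isomorphism. For nuclear algebras, we use $T$ to transport projections and finish with an Elliott intertwining, as is done in \cite{C5}.

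The same decomposition sharpens the comparison with the complete Kadison-Kastler distance. Recall that $d_{KK,cb}(\A,\B)$ is the infimum, over faithful representations on a common Hilbert space, of the supremum over $n$ of the Hausdorff distances between the unit balls of $\bM_n(\A)$ and $\bM_n(\B)$. Theorem B of \cite{RR} bounds it by $3620\sqrt{\ln d_{cb}(\A,\B)}$ when $d_{cb}(\A,\B)<1+10^{-7}$. The square root can be removed.

\smallskip
\noindent\textbf{Theorem B.} \textit{For all $C^*$-algebras $\A$ and $\B$, one has $d_{KK,cb}(\A,\B)\le10\ln d_{cb}(\A,\B)$.}
\smallskip

Separability cannot be dropped from the nuclear case of Theorem A, because of the examples of Choi and Christensen \cite{CC} (see Corollary 3.9 in \cite{RR}). Our last result says that nuclearity cannot be weakened to exactness, whatever the constant.

\smallskip
\noindent\textbf{Theorem C.} \textit{There are separable unital exact $C^*$-algebras $\A$ and $\B$ which are not $*$-isomorphic, although $d_{cb}(\A,\B)=1$ and $d_{KK,cb}(\A,\B)=0$.}
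\smallskip

The closest earlier work is the recent preprint \cite{O}. It constructs arbitrarily close separable $C^*$-algebras that are not unitarily conjugate, and makes no claim about abstract isomorphism. The deformation and the tensor norm estimate behind Theorem C are already in \cite{O}. What we add is an obstruction that does not depend on a representation, and the control of the cb-distance.

\section{Maps of distortion less than $\sqrt2$}

This section describes the structure of the isomorphisms in question. Fix $1<c<\sqrt2$ and put
$$m=\sqrt{1-c+c^{-1}},\qquad \delta=\frac{1-m}2 .$$
The numerical facts we need are
\begin{equation}\label{num}
m>0.54,\qquad \delta<0.23,\qquad \delta/m<0.43,\qquad 2c\delta<2/3,\qquad c(1-m^2)=c^2-1<1 .
\end{equation}
A linear bijection $T:\A\to\B$ is called a \emph{$c$-isomorphism} if $\|T\|_{cb}<1$ and $\|T^{-1}\|_{cb}<c$. One exists as soon as $d_{cb}(\A,\B)<c$. We always write
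$$S=c^{-1}T^{-1}.$$
Then $S$ and $T^{**}$ are $c$-isomorphisms too, and the roles of $T$ and $S$ are symmetric. Maps and operators keep their names when they are amplified to matrices. The notation $x\gg0$ means that $x\ge\eps1$ for some $\eps>0$.

Until the end of the section, $\A$ and $\B$ are unital and $T:\A\to\B$ is a $c$-isomorphism. The invertibility in the first lemma is Proposition 2.4 of \cite{RR}. The bound given there blows up as $c\to\sqrt2$, and we need one that does not.

\begin{lemma}\label{unit}
There is $m'>m$ such that, for all $n$ and all unitaries $u\in\bM_n(\A)$, the element $T(u)$ is invertible and $\|T(u)^{-1}\|\le1/m'$.
\end{lemma}
\begin{proof}
As $T$ is a $c'$-isomorphism for some $c'<c$, it is enough to obtain the bound $1/m$. Let $t=T(u)$ and $d=(1-t^*t)^{1/2}$. Applying $T^{-1}$ to the column with entries $t,d$ gives $1+\|T^{-1}(d)\|^2\le c^2$. Hence $\|d\|<1$ and $t^*t$ is invertible. The same holds for $tt^*$, so $t=w|t|$ with $w$ unitary.

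The function $f(z)=u^*S\big(w(|t|+z)(1+z|t|)^{-1}\big)$ is holomorphic on the unit disc, its values are contractions, and $f(0)=c^{-1}1$. The values of $(f-c^{-1})(1-c^{-1}f)^{-1}$ are contractions as well. Cauchy's estimate for the latter function gives $\|f'(0)\|\le1-c^{-2}$. Therefore
$$\|1-|t|^2\|\le\big\|T^{-1}\big(w(1-|t|^2)\big)\big\|=c\|f'(0)\|\le c-c^{-1}=1-m^2 .\qedhere$$
\end{proof}

Let $\sigma:\B\to\bB(H)$ be a unital $*$-representation. By the factorization theorem for cb maps, there are a unital $*$-representation $\pi:\A\to\bB(K)$ and contractions $V,W:H\to K$ with
\begin{equation}\label{dil}
\sigma T(x)=V^*\pi(x)W,\qquad x\in\A .
\end{equation}
We fix any such dilation. The next lemma is a separation argument of the kind known in control theory as the S-procedure (compare \cite{MT}).

\begin{lemma}\label{sep}
Let $m\le s\le1$ and $\mu_s=\frac{1+s}2m-\frac{1-s}2$, which is positive by \eqref{num}. There is a selfadjoint $X_s\in\pi(\A)'$ such that
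$$X_s\le VV^*\qquad\text{and}\qquad W^*\pi(x)^*X_s\pi(x)W\ge\mu_s^2$$
for all $n$ and all invertible $x\in\bM_n(\A)$ with $s\le|x|\le1$.
\end{lemma}
\begin{proof}
Let $\Omega_n\subset K^n$ be the set of vectors $\pi(x)Wh$, with $x$ as in the statement and $h\in H^n$ of norm one. It is invariant under the unitaries of $\bM_n(\A)$. If $x=u|x|$, then $\|x-\frac{1+s}2u\|\le\frac{1-s}2$. So Lemma \ref{unit} gives $\mu'>\mu_s$ such that $\|V^*k\|\ge\mu'$ for all $n$ and all $k\in\Omega_n$.

Let $\mathcal R=\pi(\A)'$ act diagonally on $K^n$, and let $\omega_k\in\mathcal R_*$ be the vector functional of $k$. We have Bures' inequality
\begin{equation}\label{bures}
\inf\big\{\|\pi(u)k-\zeta\|^2:\ u\in\bM_n(\A)\text{ unitary}\big\}\le\|\omega_k-\omega_\zeta\|,\qquad k,\zeta\in K^n .
\end{equation}
Indeed, let $k_0,\zeta_0$ represent $\omega_k,\omega_\zeta$ in the positive cone of a standard form of $\mathcal R$. Then $\|k_0-\zeta_0\|^2\le\|\omega_k-\omega_\zeta\|$, see \cite{H}. There are $\mathcal R$-linear partial isometries $v_1,v_2$ with $v_1k=k_0$ and $v_2\zeta=\zeta_0$. The contraction $y=v_2^*v_1$ lies in $\bM_n(\pi(\A)'')$ and $\langle yk,\zeta\rangle=\langle k_0,\zeta_0\rangle$. The Kaplansky and Russo-Dye theorems now give \eqref{bures}.

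In $(\mathcal R_*)_{sa}\oplus\mathbb R$, consider
$$\C=\big\{(\omega_k-\omega_\zeta,t):\ n\ge1,\ k\in\Omega_n,\ \zeta\in K^n,\ t\ge\|V^*\zeta\|^2\big\}.$$
Taking weighted direct sums shows that $\C$ is convex. By \eqref{bures}, each $(\omega,t)\in\C$ satisfies $\sqrt t\ge\mu'-\|\omega\|^{1/2}$. So $(0,\mu_s^2)$ is not in the closure of $\C$. The Hahn-Banach theorem gives $X_s\in\mathcal R_{sa}$ and $\lambda\in\mathbb R$ with
$$\langle X_sk,k\rangle-\langle X_s\zeta,\zeta\rangle+\lambda t>\lambda\mu_s^2$$
for all $k,\zeta,t$ as above. Taking $\zeta=k$ and $t$ large shows that $\lambda>0$, so we may assume $\lambda=1$. Scaling $\zeta$ gives $X_s\le VV^*$, and $\zeta=0$ gives the other inequality.
\end{proof}

Given a selfadjoint $J\in\bB(K)$, say that $Q\in\bB(K)$ is \emph{adapted} to $J$ if $\re\big(J(2Q-1)\big)\gg0$. The following facts are a form of the classical inertia theorem (see \cite{DK}).

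\begin{lemma}\label{inertia}
\begin{enumerate}
\item[(i)] An idempotent is adapted to $J$ if and only if the form of $J$ is uniformly positive on its range and uniformly negative on its kernel.
\item[(ii)] If $Q$ is adapted to $J$, then $J$ is invertible and the spectrum of $Q$ misses the line $\re z=\frac12$. The Riesz idempotent $E$ of $Q$ for the half-plane $\re z>\frac12$ is adapted to $J$.
\item[(iii)] If $e,e'$ are idempotents adapted to $J$, then $e'$ maps $eK$ isomorphically onto $e'K$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If $k_+=ek$ and $k_-=k-k_+$, then $\re\langle J(2e-1)k,k\rangle=\langle Jk_+,k_+\rangle-\langle Jk_-,k_-\rangle$.

(ii) Let $L=2Q-1$ and $\re(JL)\ge\eta>0$. For real $t$ we have $\re(J(L-it))\ge\eta$, so $J(L-it)$ is invertible. Then $J$ is onto and selfadjoint, hence invertible, and $L-it$ is invertible too. Moreover $\re(J(L-it)^{-1})\ge\eta\|L-it\|^{-2}$. Now use $2E-1=\lim_{N\to\infty}\frac1\pi\int_{-N}^N(L-it)^{-1}dt$.

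(iii) The operator $g=e+e'-1$ satisfies $\re(Jg)\gg0$, so it is invertible. Also $ge=e'e=e'g$.
\end{proof}

We apply this to $X_1$, which satisfies $X_1\le VV^*$ and $W^*X_1W\ge m^2$. The idempotent
$$e_0=W(\sigma T(1))^{-1}V^*$$
has range $WH$ and kernel $\ker V^*$. It is therefore adapted to $X_1-\eps$ whenever $0<\eps<m^2$. So $X_1$ has no spectrum in $(0,m^2)$. Let $P\in\pi(\A)'$ be its spectral projection for $[m^2,1]$. Let $\theta$ be the restriction of $\pi$ to $PK$, and view $a=PV$ and $b=PW$ as operators from $H$ to $PK$. Then
$$\sigma T(x)=a^*\theta(x)b+R(x),\qquad\text{where } R(x)=V^*(1-P)\pi(x)W .$$
The main result of the section says that the first term dominates.

\begin{thm}\label{struct}
\begin{enumerate}
\item[(i)] The operators $a,b$ are invertible, $m\le|a|,|b|\le1$, and $\|R\|_{cb}\le1-m^2$. If $\sigma$ is faithful, so is $\theta$.
\item[(ii)] If $\sigma$ is irreducible, so is $\theta$. In that case $\|a^{-1}\|\|b^{-1}\|\le1/m$ and $\|R\|_{cb}\le\delta$. Moreover $\|\sigma T(x)h\|\ge m\|h\|$ whenever $\|x\|\le1$ and $\|\theta(x)bh\|=\|bh\|$.
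\end{enumerate}
\end{thm}
\begin{proof}
(i) Both $P$ and $e_0$ are adapted to $X_1-\eps$. Lemma \ref{inertia}(iii), used in both orders, shows that $b$ and $a^*$ are invertible. Let $X_+$ be the restriction of $X_1$ to $PK$, so that $m^2\le X_+\le1$. As $X_1(1-P)\le0$, we have
\begin{equation}\label{ab}
aa^*\ge X_+,\qquad b^*X_+b\ge m^2 .
\end{equation}
Hence $|a|,|b|\ge m$. It follows that $\|(1-P)V\|^2$ and $\|(1-P)W\|^2$ are at most $1-m^2$, which bounds $\|R\|_{cb}$. If $\sigma$ is faithful and $\theta(x)=0$, then $\|x\|\le c\|R(x)\|\le c(1-m^2)\|x\|$, so $x=0$.

(ii) Suppose that $\theta$ has a nontrivial reducing subspace. Choose unit vectors $h,k\in H$ with $bh$ in this subspace and $ak$ orthogonal to it. Then $\langle\sigma T(x)h,k\rangle=\langle R(x)h,k\rangle$ for all $x$. So the functional $\langle\sigma(\cdot)h,k\rangle$ on $\B$ has norm at most $c(1-m^2)<1$. But its norm is $1$, since $\sigma$ is irreducible. Thus $\theta$ is irreducible and $X_+$ is a scalar. Now \eqref{ab} gives $\|a^{-1}\|\|b^{-1}\|\le1/m$.

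Let $x\in\bM_n(\A)$ be a contraction, $h\in H^n$ a unit vector, and $\xi=(1-P)\pi(x)Wh$. Take $\zeta\in(PK)^n$ with $\|\zeta\|\ge\|bh\|$. Since $X_+$ is a positive scalar, and $X_1(1-P)\le0$ commutes with $\pi(x)$, we get
\begin{equation}\label{key}
\|a^*\zeta+R(x)h\|^2=\|V^*(\zeta+\xi)\|^2\ge\langle X_1(\zeta+\xi),\zeta+\xi\rangle\ge\langle X_1Wh,Wh\rangle\ge m^2 .
\end{equation}
The choice $\zeta=\theta(x)bh$ gives the last assertion.

Finally, write $R(x)h=tk$ with $t\ge0$ and $\|k\|=1$. Put $\zeta_0=(a^*)^{-1}k$ and $\tau_0=\|bh\|/\|\zeta_0\|$. By \eqref{key} with $\zeta=-\tau\zeta_0$, we have $|t-\tau|\ge m$ for every $\tau\ge\tau_0$. This forces $\tau_0\ge t+m$. On the other hand,
$$\tau_0+t=\|V^*(\tau_0\zeta_0+\xi)\|\le\|\tau_0\zeta_0+\xi\|\le\|Wh\|\le1 .$$
So $2t+m\le1$, that is, $t\le\delta$.
\end{proof}

Say that $y$ has a \emph{gap} if the spectrum of $|y|$ lies in $[0,\delta]\cup[m,1]$. In that case let $\widehat y=yf(|y|)$, where $f=0$ on $[0,\delta]$ and $f(t)=1/t$ on $[m,1]$. This is a partial isometry in the $C^*$-algebra generated by $y$. We put $\ls(y)=\widehat y\,\widehat y^{\,*}$ and $\rs(y)=\widehat y^{\,*}\widehat y$.

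\begin{cor}\label{gap}
Let $v,v'\in\A$ be partial isometries and let $p\in\A$ be a projection.
\begin{enumerate}
\item[(i)] $T(v)$ has a gap.
\item[(ii)] If $vv^*=v'v'^*$, then $\|\ls(Tv)-\ls(Tv')\|\le0.86$. If $v^*v=v'^*v'$, then $\|\rs(Tv)-\rs(Tv')\|\le0.86$.
\item[(iii)] If $w=\widehat{T(p)}$, then $\|p-\ls(Sw)\|\le2/3$.
\end{enumerate}
\end{cor}
\begin{proof}
Recall that for projections $\|q-q'\|$ is the larger of $\|(1-q)q'\|$ and $\|(1-q')q\|$, and that these two numbers agree when both are less than $1$. For (i) and (ii) it suffices to work in an irreducible representation $\sigma$. Put $y=\sigma T(v)$ and $y_0=a^*\theta(v)b$, so that $\|y-y_0\|\le\delta$.

(i) We have $\|yh\|\ge m\|h\|$ on the range of the idempotent $b^{-1}\theta(v^*v)b$, and $\|yh\|\le\delta\|h\|$ on its kernel. For $\delta<t<m$ this idempotent is adapted to $y^*y-t^2$, which is therefore invertible.

(ii) The range of $y_0$ is the closed subspace $a^*\theta(vv^*)PK$. The projection $q$ onto it depends only on $vv^*$. From $\|a^{-1}\|\|b^{-1}\|\le1/m$ we get $y_0y_0^*\ge m^2q$. Hence
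$$\|(1-\ls(y))q\|\le\frac{\|(1-\ls(y))y_0\|}m\le\frac{2\delta}m<1,\qquad \|(1-q)\ls(y)\|\le\frac{\|(1-q)y\|}m\le\frac\delta m .$$
So $\|\ls(y)-q\|\le0.43$, and the first claim follows. For the second, apply it to the map $x\mapsto T(x^*)^*$.

(iii) Let $\lambda=1-\delta$ be the midpoint of $[m,1]$. Then $\|T(p)-\lambda w\|\le\delta$, so $\|p-\lambda cS(w)\|\le c\delta$. By (i), $S(w)$ has a gap. We obtain $\|(1-\ls(Sw))p\|\le2c\delta$ and $\|(1-p)\ls(Sw)\|\le\delta/(\lambda m)$. Both numbers are less than $2/3$.
\end{proof}

\section{The optimal Amir-Cambern theorem}

\subsection{Correction to an algebra isomorphism}

We need the averaging theorem of Christensen and Sinclair (\cite{CS}, see also Theorem 1.7.4 in \cite{SS}). For a row $r=(r_1,\dots,r_n)$, the notation $\Psi(xr)r^*$ stands for $\sum_k\Psi(xr_k)r_k^*$.

\begin{thm}[Christensen-Sinclair]\label{CS}
Every von Neumann algebra $\M$ has a net $(r_i)$ of finite rows over $\M$, with $r_ir_i^*=1$, satisfying the following. For each cb map $\Psi:\M\to\M$ there is $\lambda\in\M$ such that $\Psi(xr_i)r_i^*\to\lambda x$ ultraweakly for all $x\in\M$.
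\end{thm}

In these references the rows may be infinite. Finite rows suffice: truncate a row to $r$ and append the entry $(1-rr^*)^{1/2}$, which changes the sums by terms tending ultraweakly to $0$. By taking adjoints, one also has $r_i\Psi(r_i^*x)\to x\lambda'$ for some $\lambda'\in\M$ and all $x$.

\begin{prop}\label{vN}
Let $T:\M\to\N$ be a normal $c$-isomorphism between von Neumann algebras. There is a bounded algebra isomorphism $\Phi:\M\to\N$ such that $(1-t)T(u)T(1)^{-1}+t\Phi(u)$ is invertible for every unitary $u\in\M$ and every $t\in[0,1]$.
\end{prop}
\begin{proof}
Let $\N\subset\bB(H)$, and write $T=V^*\pi(\cdot)W$ as in \eqref{dil}. Cut $\pi$ down successively to its normal part, to the closed span $[\pi(\M)WH]$, and to $[\pi(\M)VH]$. We may thus assume that $\pi$ is normal and that
\begin{equation}\label{min}
K=[\pi(\M)WH]=[\pi(\M)VH].
\end{equation}
Let $X=X_m$ and $\mu=\mu_m$ be given by Lemma \ref{sep}. Put $\eps=\mu^2/2$ and $J=X-\eps$, and define
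$$\W=\{U\in\bB(H,K):V^*\pi(\M)U\subset\N\},\qquad \D=\{U\in\W:V^*U=1,\ U^*JU\gg0\}.$$
The space $\W$ is a weakly closed $\pi(\M)$-$\N$-bimodule. When $V^*U=1$, the condition $U^*JU\gg0$ reads $\|(VV^*-J)^{1/2}U\|<1$. So $\D$ is convex. It contains $U_0=WT(1)^{-1}$. For $U\in\D$, the idempotent $UV^*$ is adapted to $J$. Our goal is an element of $\D$ whose range is invariant under $\pi(\M)$.

\smallskip
\emph{Step 1: averaging over $\N$.} Write $\pi S(y)=V_1^*\rho(y)W_1$, with $\rho$ a unital $*$-representation of $\N$ and $V_1,W_1$ contractions. Let $(r_i)$ be the net of Theorem \ref{CS} for $\N$. Passing to a subnet, we form the weak limits
$$Z=\lim_i\rho(r_i)W_1Wr_i^*,\qquad Y=cV_1^*Z=\lim_i\pi(T^{-1}(r_i))Wr_i^* .$$
Note that $ZH\subset[\rho(\N)W_1K]$, that $\|Y\|\le c$ and that $V^*Y=1$. For $x\in\M$, Theorem \ref{CS} gives $\lambda_x\in\N$ with
$$cV^*\pi(x)V_1^*\rho(y)Z=\lim_iT\big(xT^{-1}(yr_i)\big)r_i^*=\lambda_xy,\qquad y\in\N .$$
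Taking $y=1$ shows that $V^*\pi(x)Y=\lambda_x$, so $Y\in\W$. Then \eqref{min} gives
\begin{equation}\label{Y}
Yy=cV_1^*\rho(y)Z,\qquad y\in\N .
\end{equation}

We claim that $Y\in\D$. If $r$ is a row of length $n$ with $rr^*=1$, then
$$u=\begin{pmatrix}r&0\\1-r^*r&r^*\end{pmatrix}\in\bM_{n+1}(\N)$$
is unitary. By Lemma \ref{unit}, $S(u)$ is invertible and $m\le|S(u)|\le1$. Hence $\widetilde Y=c\,\pi(S(u))Wu^*$ satisfies $\widetilde Y^*X\widetilde Y\ge\mu^2$. Its upper left entry is $Y_r=\pi(T^{-1}(r))Wr^*$. Since $V^*\widetilde Y=1$, the other entries of its first column take values in $\ker V^*$, where the form of $X$ is nonpositive. So $Y_r^*XY_r\ge\mu^2$, or equivalently $\|(VV^*-X)^{1/2}Y_r\|^2\le1-\mu^2$. This passes to weak limits. Thus $Y^*JY\ge\mu^2-\eps c^2>0$.

\smallskip
\emph{Step 2: averaging over $\M$.} Let $(s_j)$ be the net of Theorem \ref{CS} for $\M$. Passing to a subnet, we form the weak limit
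$$Q=\lim_j\pi(s_j)YV^*\pi(s_j)^* .$$
As $J$ commutes with $\pi(\M)$ and $YV^*$ is adapted to $J$, so is $Q$. As $YV^*\W\subset Y\N\subset\W$, we also have $Q\W\subset\W$.

We claim that $Q\in\pi(\M)'$. Put $G_j(x)=c\,\pi(s_j)V_1^*\rho(T(s_j^*x))$, an operator of norm at most $c\|x\|$. By \eqref{Y}, $Q\pi(x)W=\lim_jG_j(x)Z$. For $y\in\N$, Theorem \ref{CS} and the normality of $\pi$ give $\lambda_y'\in\M$ such that
$$G_j(x)\rho(y)W_1=\pi\Big(s_jT^{-1}\big(T(s_j^*x)y\big)\Big)\longrightarrow\pi(x\lambda'_y)$$
weakly, for all $x\in\M$. So $G_j(x)-\pi(x)G_j(1)$ tends weakly to $0$ on $[\rho(\N)W_1K]$, which contains $ZH$. Hence $Q\pi(x)W=\pi(x)QW$ for all $x$, and the claim follows from \eqref{min}.

\smallskip
\emph{Step 3: the homomorphism.} Let $E\in\pi(\M)'$ be the Riesz idempotent of $Q$ from Lemma \ref{inertia}(ii). By Runge's theorem it is a norm limit of polynomials in $Q$, so $EY\in\W$. Lemma \ref{inertia}(iii), applied to $E$ and $YV^*$ in both orders, shows that $EY:H\to EK$ and $V^*:EK\to H$ are invertible. Therefore
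$$U_1=EY(V^*EY)^{-1}$$
belongs to $\D$, and its range $EK$ is invariant. Put $\Phi(x)=V^*\pi(x)U_1\in\N$. Invariance means that $\pi(x)U_1=U_1\Phi(x)$, so $\Phi$ is a unital homomorphism.

Let $U_t=(1-t)U_0+tU_1\in\D$ and
$$T_t(x)=V^*\pi(x)U_t=(1-t)T(x)T(1)^{-1}+t\Phi(x).$$
For a unitary $u$, both $U_tV^*$ and $\pi(u)U_tV^*\pi(u)^*$ are adapted to $J$. So $T_t(u)$ is invertible, again by Lemma \ref{inertia}(iii).

\smallskip
\emph{Step 4: bijectivity.} Write $J=J_+-J_-$, and let $P'$ be the support of $J_+$. The idempotent $e_0=U_0V^*$ is adapted to every operator on the segment from $X_1-\eps$ to $J$, so all these operators are invertible. Hence $P'$ is homotopic in $\pi(\M)'$ to the projection $P$ of Theorem \ref{struct}, and so unitarily equivalent to it. Thus $\pi$ is faithful on $P'K$.

Fix $t$. As $P'$ is adapted to $J$, the operator $J_+^{1/2}U_t:H\to P'K$ is invertible. There is also $\kappa<1$ with $U_t^*J_-U_t\le\kappa U_t^*J_+U_t$. For $h\in H$ and $\zeta=J_+^{1/2}U_th$, we get
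$$\|T_t(x)h\|^2\ge\langle J\pi(x)U_th,\pi(x)U_th\rangle\ge\|\pi(x)\zeta\|^2-\kappa\|x\|^2\|\zeta\|^2 .$$
The supremum of the right-hand side over unit vectors $\zeta\in P'K$ is $(1-\kappa)\|x\|^2$. So each $T_t:\M\to\N$ is bounded below. The path $(T_t)$ is norm continuous and $T_0$ is onto. By the method of continuity, $T_1=\Phi$ is bijective.
\end{proof}

\subsection{Transport of projections}

In this subsection $\A$ and $\B$ are separable, possibly non-unital, and $T:\A\to\B$ is a $c$-isomorphism. We also write $T$ for the $c$-isomorphism $T^{**}\otimes\id$ defined on $\A^{**}\bar\otimes\bB(\ell_2)=(\A\otimes\bK)^{**}$. It is a bimodule map over $\bB(\ell_2)$, and Corollary \ref{gap} applies to it. Let
$$\mathfrak A=\big\{x\in\A^{**}\bar\otimes\bB(\ell_2):\ x(1\otimes k),\,(1\otimes k)x\in\A\otimes\bK\text{ for all }k\in\bK\big\},$$
and define $\mathfrak B$ likewise. These are $C^*$-algebras of multipliers of $\A\otimes\bK$ and $\B\otimes\bK$, and $T(\mathfrak A)=\mathfrak B$.

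A \emph{frame} of $\A$ is a column $\ff=(f_i)_{i\ge1}$ with entries in $\A$ such that $\sum f_i^*f_i=1$ in $\A^{**}$. We view it as a matrix supported on the first column. By Dini's theorem the series converges strictly, so $\ff$ is a multiplier of $\A\otimes\bK$. If $\ff,\ff'$ are frames, then $\ff'\ff^*$ is a partial isometry in $\mathfrak A$. An increasing approximate unit $(e_i)$, with $e_0=0$, gives the frame $((e_i-e_{i-1})^{1/2})_i$.

The polar decomposition argument in the next proof is due to Brown (Theorem 3.1 in \cite{Br}).

\begin{lemma}\label{frame}
For every frame $\ff$ of $\A$, there is a frame $\fg$ of $\B$ with $\fg\fg^*=\ls(T(\ff\ff^*))$.
\end{lemma}
\begin{proof}
Let $q=\ls(T(\ff\ff^*))\in\mathfrak B$. By Lemma \ref{unit}, $\rs(T(1\otimes e_{11}))=1\otimes e_{11}$. By Corollary \ref{gap}(ii), the subprojection $\rs(T\ff)$ of $1\otimes e_{11}$ is at distance less than $1$ from it, hence equal to it. The same corollary gives $\|\ls(T\ff)-q\|<1$. So the column $qT(\ff)$ has right support $1$ and left support $q$.

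Let $h$ be a strictly positive contraction in $q(\B\otimes\bK)q$. The column $\xi=hT(\ff)$ has the same supports. It belongs to $\B\otimes\bK$, because $h$ does and $T(\ff)$ has entries in $\B$. In its polar decomposition $\xi=\fg|\xi|$ we have $\fg^*\fg=1$ and $\fg\fg^*=q$. The elements $h_n=(\xi\xi^*)^{1/n}$ increase to $q$, and $h_n\fg\in\B\otimes\bK$. The diagonal entries of $q$ lie in $\B$, so $\|(1\otimes e_{ii})(q-h_n)\|\to0$ for each $i$ by Dini's theorem. Hence the entries of $\fg$ lie in $\B$.
\end{proof}

Below, $C$ denotes absolute constants, which may change from line to line. For a finite selfadjoint set $\Sigma\subset\bB(\ell_2)$, put $[x]=\max_{g\in\Sigma}\|gx-xg\|$. This seminorm is $*$-invariant, satisfies the Leibniz inequality, and is not increased by $T$ or $S$. Cauchy's formula and the bound $[x^{-1}]\le\|x^{-1}\|^2[x]$ give two estimates.
\begin{enumerate}
\item[(a)] If $y$ has a gap, then $[\widehat y\,]\le C[y]$.
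\item[(b)] If $p,p'$ are projections with $\|p-p'\|\le0.86$, then $v=p'p(pp'p+1-p)^{-1/2}$ satisfies $v^*v=p$, $vv^*=p'$ and $[v]\le C([p]+[p'])$.
\end{enumerate}

\begin{defi}
Let $F$ be a finite selfadjoint subset of the unit ball of $\A$, and let $\eps>0$. A completely positive contraction $\alpha:\A\to\B$ is an $(F,\eps)$-model of $T$ if there are a possibly degenerate $*$-representation $\Gamma:\A\to\bB(\ell_2)$ and frames $\ff$ of $\A$ and $\fg$ of $\B$ such that $\fg\fg^*=\ls(T(\ff\ff^*))$ and
$$\|\Gamma(x)\ff-\ff x\|\le\eps,\qquad\|\Gamma(x)\fg-\fg\alpha(x)\|\le\eps,\qquad x\in F .$$
\end{defi}

Such a map satisfies $\|\alpha(xy)-\alpha(x)\alpha(y)\|\le3\eps$ whenever $x,y,xy\in F$.

\begin{lemma}\label{exist}
If $\A$ is nuclear, then $T$ has an $(F,\eps)$-model for all $F$ and $\eps$.
\end{lemma}
\begin{proof}
We first build $\Gamma$ and $\ff$, as in the Kasparov-Voiculescu theorem. Let $\eta>0$. Choose completely positive contractions $\varphi:\A\to\bM_k$ and $\psi:\bM_k\to\A$ such that $\psi\varphi$ moves $x$ and $x^*x$ by at most $\eta^2/3$ for $x\in F$. Write $\varphi=v^*\Gamma_0(\cdot)v$ by Stinespring's theorem, with $v$ a contraction. The entries of the square root of the Choi matrix of $\psi$ form a column $d$ of length $k^2$ over $\A$ with $\psi(y)=d^*(1_k\otimes y)d$. Put $\ff_0=(1_k\otimes v)d$, take any frame $\ff_1$, and set
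$$\Gamma=(1_k\otimes\Gamma_0)\oplus0,\qquad \ff=\begin{pmatrix}\ff_0\\ \ff_1(1-\ff_0^*\ff_0)^{1/2}\end{pmatrix}.$$
Then $\ff$ is a frame and $\ff^*\Gamma(\cdot)\ff=\psi\varphi$. Expanding $|\Gamma(x)\ff-\ff x|^2$ gives $\|\Gamma(x)\ff-\ff x\|\le\eta$ on $F$.

Let $p=\ff\ff^*$ and $q=\ls(Tp)$, and write $q=\fg\fg^*$ by Lemma \ref{frame}. For $\Sigma=\Gamma(F)$ we have $[p]\le2\eta$, so $[q]\le C\eta$ by (a). Thus $\alpha_0(x)=\fg^*\Gamma(x)\fg$ satisfies $\|\Gamma(x)\fg-\fg\alpha_0(x)\|\le C\eta$ on $F$.

The values of $\alpha_0$ are multipliers of $\B$. Write $q=T(p)y$ with $y\in\mathfrak B$ and $\|y\|\le2$. For $x\in F$, the element $\alpha_0(x)=\fg^*T(\Gamma(x)p)y\fg$ is within $2\eta$ of $\fg^*T(\ff x\ff^*)y\fg$, which lies in $\B$. So if $e$ is far enough along an approximate unit of $\B$, the map $\alpha=e\alpha_0(\cdot)e$ is within $5\eta$ of $\alpha_0$ on $F$. For small $\eta$ it is the required model.
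\end{proof}

\begin{prop}\label{comp}
Let $\alpha$ be an $(F,\eps)$-model of $T$ and $\beta$ a $(G,\eps)$-model of $S$, with $\alpha(F)\subset G$. There is a $*$-automorphism $\gamma$ of $\A$ such that $\|\beta\alpha(x)-\gamma(x)\|\le C\eps$ for $x\in F$.
\end{prop}
\begin{proof}
Let $\Gamma,\ff,\fg$ be the data for $\alpha$. Let $\Gamma',\fg',\ff'$ be those for $\beta$, where $\fg'$ is a frame of $\B$ and $\ff'$ is a frame of $\A$ with $\ff'\ff'^*=\ls(S(\fg'\fg'^*))$. Place the two sets of data in the two summands of $\ell_2\oplus\ell_2\cong\ell_2$. Let $\Sigma$ consist of the operators $g_x=\Gamma(x)\oplus\Gamma'(\alpha(x))$, $x\in F$. Up to errors of norm at most $\eps$,
\begin{equation}\label{four}
g_x\ff\approx\ff x,\qquad g_x\fg\approx\fg\alpha(x),\qquad g_x\fg'\approx\fg'\alpha(x),\qquad g_x\ff'\approx\ff'\beta\alpha(x).
\end{equation}
Put $p=\ff\ff^*$, $w=\widehat{T(p)}$, $v=\fg\fg'^*$ and $q'=\fg'\fg'^*$. By \eqref{four} and (a), the seminorm of each of them is at most $C\eps$. Note that $vv^*=ww^*$ and $v^*v=q'$. Consider the following projections of $\mathfrak A$:
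$$p,\quad\ls(Sw),\quad\ls(Sv),\quad\rs(Sv),\quad\rs(Sq'),\quad\ls(Sq')=\ff'\ff'^* .$$
By Corollary \ref{gap}, two consecutive ones are either at distance at most $0.86$, or are the two supports of $\widehat{S(v)}$ or of $\widehat{S(q')}$. Multiplying the five partial isometries given by (a) and (b), we obtain $v'\in\mathfrak A$ with
$$v'^*v'=\ff\ff^*,\qquad v'v'^*=\ff'\ff'^*,\qquad[v']\le C\eps .$$
Then $u=\ff'^*v'\ff$ is a unitary multiplier of $\A$. By \eqref{four}, $\|ux-\beta\alpha(x)u\|\le C\eps$ on $F$. Take $\gamma=u(\cdot)u^*$.
\end{proof}

\subsection{Proofs of Theorems A and B}

\begin{proof}[Proof of Theorem A]
Choose $c$ with $d_{cb}(\A,\B)<c<\sqrt2$ and a $c$-isomorphism $T:\A\to\B$, and extend $T$ to the biduals. Proposition \ref{vN} gives an algebra isomorphism $\Phi:\A^{**}\to\B^{**}$. We will use Gardner's theorem \cite{Ga}: two $C^*$-algebras that are isomorphic as algebras are $*$-isomorphic.

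\smallskip
\emph{The von Neumann case.} Let $\mathcal E:\A^{**}\to\A$ be the normal $*$-homomorphism extending the identity. Its kernel is $(1-z)\A^{**}$ for a central projection $z$, and $x\mapsto zx$ is a $*$-isomorphism of $\A$ onto $z\A^{**}$. The central idempotent $z'=\Phi(z)$ is a projection, and $\Phi(z\A^{**})=z'\B^{**}$. So it suffices to show that $y\mapsto z'y$ is a bijection of $\B$ onto $z'\B^{**}$.

Let $\sigma$ be an irreducible representation of the $C^*$-algebra $\B^{**}$, and let $\theta$ be as in Theorem \ref{struct}. Both $\theta(z)$ and $\sigma(z')$ are $0$ or $1$, and we claim that they are equal. The operator $y=\sigma(T(z)T(1)^{-1})$ satisfies $\|y-\theta(z)\|\le\delta/m<\frac12$. Put $y_t=(1-t)y+t\sigma(z')$. By Proposition \ref{vN} applied to $u=z+\lambda(1-z)$, the operator $y_t+\lambda(1-y_t)$ is invertible for $|\lambda|=1$. So the spectrum of $y_t$ never meets the line of real part $\frac12$, which proves the claim.

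As $\sigma$ is arbitrary, Theorem \ref{struct}(ii) now yields
$$\|z'T((1-z)x)\|\le\delta\|x\|,\qquad\|(1-z')T(zx)\|\le\delta\|x\|,\qquad x\in\A^{**}.$$
For $x\in\A$ we deduce $\|z'T(x)\|\ge\|T(zx)\|-2\delta\|x\|\ge(c^{-1}-2\delta)\|x\|$. This gives injectivity. Next, the map $T'(x)=T(x)-z'T(x-\mathcal Ex)$ on $\A^{**}$ satisfies $\|T'-T\|\le2\delta<c^{-1}$, so it is onto $\B^{**}$. Since $z'T'(x)=z'T(\mathcal Ex)\in z'\B$, this gives surjectivity.

\smallskip
\emph{The nuclear case.} The algebra $\B$ is separable. It is also nuclear, because $\B^{**}\cong\A^{**}$ and nuclearity is equivalent to injectivity of the bidual. So Lemma \ref{exist} and Proposition \ref{comp} apply to both $T$ and $S$. Enumerate countable dense multiplicative subsemigroups $(x_i)$ and $(y_i)$ of the unit balls of $\A$ and $\B$.

We choose $(F_j,2^{-j})$-models $\alpha_j$ of $T$, $(G_j,2^{-j})$-models $\beta_j$ of $S$, and automorphisms $\gamma_j$ of $\A$ and $\gamma_j'$ of $\B$, in the order
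$$F_1,\ \alpha_1,\ G_1,\ \beta_1,\ \gamma_1,\ F_2,\ \alpha_2,\ \gamma_1',\ G_2,\ \beta_2,\ \gamma_2,\ \dots$$
With $\Pi_j=\gamma_{j-1}\cdots\gamma_1$ and $\Pi'_j=\gamma'_{j-1}\cdots\gamma'_1$, we require
$$\alpha_j(F_j)\subset G_j,\qquad\beta_j(G_j)\subset F_{j+1},\qquad\Pi_j(x_i)\in F_j,\quad\Pi_j'(y_i)\in G_j\quad(i\le j).$$
The automorphisms come from Proposition \ref{comp}. Thus $\beta_j\alpha_j$ is within $C2^{-j}$ of $\gamma_j$ on $F_j$, and $\alpha_{j+1}\beta_j$ is within $C2^{-j}$ of $\gamma_j'$ on $G_j$.

Put $\tilde\alpha_j=\Pi_j'^{-1}\alpha_j\Pi_j$ and $\tilde\beta_j=\Pi_{j+1}^{-1}\beta_j\Pi_j'$. Then $\tilde\beta_j\tilde\alpha_j$ and $\tilde\alpha_{j+1}\tilde\beta_j$ are within $C2^{-j}$ of the identity on $\Pi_j^{-1}F_j$ and $\Pi_j'^{-1}G_j$ respectively. Comparing both terms with $\tilde\alpha_{j+1}\tilde\beta_j\tilde\alpha_j(x_i)$ gives $\|\tilde\alpha_{j+1}(x_i)-\tilde\alpha_j(x_i)\|\le C2^{-j}$ for $j\ge i$. The same holds for the $\tilde\beta_j$. So these two sequences of completely positive contractions converge pointwise. Their limits are multiplicative and inverse to each other.

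\smallskip
\emph{Optimality.} Let $\A$ be $\bK$ or $\bB(\ell_2)$, and let $s_1,s_2$ be isometries on $\ell_2$ with $s_1s_1^*+s_2s_2^*=1$. The map $(x,y)\mapsto s_1x+s_2y$ is a bijection of $\A\oplus\A$ onto $\A$. At every matrix level, $\|s_1x+s_2y\|=\|x^*x+y^*y\|^{1/2}$ lies between $\max(\|x\|,\|y\|)$ and $\sqrt2\max(\|x\|,\|y\|)$. So $d_{cb}(\A\oplus\A,\A)\le\sqrt2$. The algebra $\A$ is prime and $\A\oplus\A$ is not, so equality holds by the first part.
\end{proof}

\begin{proof}[Proof of Theorem B]
Since $d_{KK,cb}\le1$, we may assume $d_{cb}(\A,\B)<c<e^{1/10}$. Extend a $c$-isomorphism $T$ to the biduals. Take the direct sum of the decompositions of Theorem \ref{struct} over a separating family of irreducible representations of $\B^{**}$. We obtain a faithful representation of $\B^{**}$ in which $T=a^*\theta(\cdot)b+R$, with $a,b$ invertible, $m\le|a|,|b|\le1$ and $\|R\|_{cb}\le\delta$. As $c\delta<1$, the representation $\theta$ is faithful.

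Write $a=u|a|$ and $b=v|b|$, and put $j=u^*\theta(\cdot)v$ and $\theta'=u^*\theta(\cdot)u$. We have $1-m=(c-c^{-1})/(1+m)\le1.3(c-1)$, so
$$\eta:=\|T-j\|_{cb}\le2(1-m)+\delta\le3.25(c-1).$$
A contraction $x\in\bM_n(\A)$ factors as $x_1x_2^*$ with contractions $x_1,x_2\in\bM_n(\A)$. Then $\theta'(x)=j(x_1)j(x_2)^*$ is within $2\eta$ of the contraction $T(x_1)T(x_2)^*\in\bM_n(\B)$. Conversely, factor a contraction $y\in\bM_n(\B)$ as $y_1y_2^*$ in the same way, and let $x_i=S(y_i)$. Then $\theta'(x_1x_2^*)$ is within $2\eta$ of $c^{-2}y$. Therefore
$$d_{KK,cb}(\A,\B)\le2\eta+1-c^{-2}\le8.5(c-1)\le10\ln c .$$
Let $c$ decrease to $d_{cb}(\A,\B)$.
\end{proof}

\subsection{Instability without nuclearity}

Let $\bF$ be the free group on generators $a_1,a_2,\dots$, and let $(\xi_g)$ be the basis of $\ell_2(\bF)$. Let $\lambda$ and $\rho$ be the left and right regular representations, and put $\C=C^*_\lambda(\bF)$. The deformation in the next lemma is that of Pytlik and Szwarc \cite{PS} (see also \cite{BOT} and \cite{O}). We include the short proof.

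\begin{lemma}\label{PS}
For $0\le s\le\frac12$ there is a unitary representation $\pi_s$ of $\bF$ on $\ell_2(\bF)$ such that $\langle\pi_s(a_i)\xi_e,\xi_e\rangle=s$ for all $i$, and $\|\pi_s(g)-\lambda(g)\|\le4s$ for all $g$.
\end{lemma}
\begin{proof}
Put $\pi_s(a_i)=R_i\lambda(a_i)$. Here $R_i$ is the rotation of the plane spanned by $\xi_e,\xi_{a_i}$ that sends $\xi_{a_i}$ to $\sqrt{1-s^2}\,\xi_{a_i}+s\xi_e$, extended by the identity. Let $e=g_0,\dots,g_n=g$ be the initial subwords of a reduced word $g$. Then $\pi_s(g)\lambda(g)^{-1}=R'_1\cdots R'_n$, where $R'_k$ rotates the plane of $\xi_{g_{k-1}},\xi_{g_k}$ by $\pm\arcsin s$.

This product fixes every $\xi_h$ off the path. In the basis $(\xi_{g_k})$, its diagonal entries are within $s^2$ of $1$. Its entries have modulus at most $s^k$ on the $k$-th superdiagonal and at most $s$ on the first subdiagonal, and they vanish further below. So its distance to $1$ is at most $s^2+s/(1-s)+s\le4s$.
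\end{proof}

On $\ell_2(\bF)\otimes\ell_2(\bF)\otimes\ell_2$, consider the unitary $U_s=\sum_ge_{gg}\otimes\pi_s(g)\otimes1$ of Fell's absorption principle. As in \cite{O}, we use it to deform an embedding of $\C$. The faithful representation $\tau_s(x)=U_s(x\otimes1\otimes1)U_s^*$ satisfies
$$\tau_s(\lambda(g))=\lambda(g)\otimes\pi_s(g)\otimes1,\qquad\|\tau_s-\tau_0\|_{cb}\le8s .$$
Let $\J=\C\otimes\bK(\ell_2(\bF)\otimes\ell_2)$. The algebra $\tau_s(\C)$ multiplies $\J$, and it meets $\J$ only in $0$ because of the third tensor factor. So
$$\A_s=\J+\tau_s(\C)$$
is a split extension of $\C$ by $\J$. It is separable and unital, and it is exact as a split extension of exact algebras. Its centre is trivial, since it generates a factor.

\begin{prop}\label{ex}
For $0<s\le\frac12$, we have $d_{cb}(\A_0,\A_s)\le(1+8s)^2$, but $\A_0$ and $\A_s$ are not $*$-isomorphic.
\end{prop}
\begin{proof}
Consider the bijection $y+\tau_0(x)\mapsto y+\tau_s(x)$, where $y\in\J$ and $x\in\C$. The quotient maps onto $\C$ are complete contractions. So this bijection and its inverse are within $8s$ of the inclusion maps in cb-norm, which gives the estimate.

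We claim that for each $y\in\J$, the map $x\mapsto y^*\tau_0(x)y$ from $\C$ to $\J$ is nuclear. It suffices to check this on an approximate unit. So let $y=1\otimes p_F\otimes p$, where $p_F$ projects onto $\ell_2(F)$ for a finite set $F\subset\bF$, and $p$ is a projection of finite rank. The map is then the compression $x\mapsto p_Fxp_F$ followed by the $*$-homomorphism $e_{gh}\mapsto\lambda(gh^{-1})\otimes e_{gh}\otimes p$ on the matrix algebra $\bB(\ell_2(F))$. This proves the claim.

Suppose that $\Phi:\A_0\to\A_s$ is a $*$-isomorphism. The ideal $\J$ is stable and $\C$ has a faithful trace. So in both algebras, $\J$ is the set of $y$ such that $y^*y$ is killed by all tracial states. Hence $\Phi(\J)=\J$, and there is an automorphism $\gamma$ of $\C$ with $\Phi\tau_0(x)-\tau_s\gamma(x)\in\J$ for all $x$.

Let $y_n=1\otimes p_{\{e\}}\otimes e_{nn}$, and identify $y_n\J y_n$ with $\C$. By the claim, the maps $x\mapsto y_n\Phi\tau_0(x)y_n$ from $\C$ to $\C$ are nuclear. Since $\|y_nyy_n\|\to0$ for $y\in\J$, they converge pointwise to $\varphi\gamma$, where
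$$\varphi(\lambda(g))=\langle\pi_s(g)\xi_e,\xi_e\rangle\lambda(g).$$
So the unital completely positive map $\varphi$ is nuclear, and $\varphi\otimes\id$ is contractive from the minimal to the maximal tensor product. We conclude with the norm test used in \cite{O}. Evaluation at $\xi_e$, Fell absorption and the standard bound for sums of free generators give
$$ns\le\Big\|\sum_{i=1}^n\varphi(\lambda(a_i))\rho(a_i)\Big\|\le\Big\|\sum_{i=1}^n\lambda(a_i)\otimes\rho(a_i)\Big\|=\Big\|\sum_{i=1}^n\lambda(a_i)\Big\|\le2\sqrt n .$$
This fails for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem C]
We take direct sums, as in Corollary 3.9 of \cite{RR}. Let $\B$ be the unitization of the $c_0$-sum of countably infinitely many copies of each $\A_{1/k}$, $k\ge2$. Let $\A=\A_0\oplus\B$. Both algebras are separable, unital and exact.

Since $\B\cong\A_{1/k}\oplus\B$, the maps of Proposition \ref{ex} give $d_{cb}(\A,\B)\le(1+8/k)^2$ for every $k$. So $d_{cb}(\A,\B)=1$, and $d_{KK,cb}(\A,\B)=0$ by Theorem B.

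The summands cut out by the minimal central projections of $\B$ are the algebras $\A_{1/k}$, whereas those of $\A$ include $\A_0$. By Proposition \ref{ex}, $\A$ and $\B$ are not $*$-isomorphic.
\end{proof}

\end{document}
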